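\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\PK}{\mathcal{K}}
\DeclareMathOperator{\Core}{Core}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\BB}{\mathcal B_n}
\newcommand{\LL}{\mathcal L}
\newcommand{\fp}{\ast^{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand\defin[1]{\textbf{#1}}

\title{Free Burnside groups: from finitely generated normal subgroups\\ to dynamics on the perfect kernel}
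\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Schreier's theorem on normal subgroups of free groups fails for free Burnside groups. For every large odd $n$ and every $m\geq 2$, the group $B(m,n)$ has a non-trivial finitely generated normal subgroup of infinite index. The quotient can be chosen to contain every recursively presented group of exponent $n$. Non-trivial finitely generated normal subgroups of infinite index also exist in every non-trivial free product of finitely generated groups in the Burnside variety. We deduce that the action of $B(m,n)$ on its perfect kernel has a Cantor set with trivial action as a factor, whereas in infinite rank the action is highly topologically transitive. For large odd exponents this answers the dynamical questions of Azuelos and Gaboriau on Burnside groups. We also show that no algorithm decides whether a finite set generates $B(m,n)$.
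\end{abstract}

\noindent{\small\textbf{MSC-classification:} 20F50; 20E07; 20F06; 20F10; 37B05}

\tableofcontents

\section{Introduction}

A countable group $G$ acts by conjugation on the compact space $\Sub(G)$ of its subgroups, and on the largest closed subset of $\Sub(G)$ without isolated points, the \defin{perfect kernel} $\PK(G)$. Azuelos and Gaboriau \cite{AG} found that many negatively curved groups behave like free groups in this respect: the perfect kernel is the set of all infinite index subgroups, and the action on it is highly topologically transitive. They asked what happens for the free Burnside groups
\[B(m,n)=\la z_1,\dots,z_m \mid g^n=1 \text{ for all } g\ra\]
and for their infinite rank analogue $B(\N,n)$ \cite[Question 3.9]{AG}.

This is tied to an algebraic problem. A finitely generated normal subgroup $N$ of $G$ places a clopen invariant copy of $\Sub(G/N)$ inside $\Sub(G)$, and so can destroy transitivity. In a free group, a non-trivial finitely generated normal subgroup has finite index, by a classical theorem of Schreier \cite{Schreier}. The same is true in free products \cite{Baumslag}.

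For large odd $n$, free Burnside groups share many features of free groups. They are infinite and their centralisers are cyclic \cite{Adian}. They are SQ-universal among groups of exponent $n$ \cite{Sonkin}, and they support a small cancellation theory \cite{CG}. Our main result is that Schreier's theorem nevertheless fails for them, in every finite rank $m\ge2$.

Throughout the paper, $n_0$ is a sufficiently large absolute constant and \emph{$n$ is an odd integer with $n\geq n_0$}. We write $\BB$ for the variety of groups satisfying the law $g^n=1$.

\begin{theoremintro}[Theorem \ref{thm: free}]\label{intro: free}
For every $m\geq2$, the group $B(m,n)$ has a non-trivial finitely generated normal subgroup $N$ of infinite index. Moreover, $N$ can be chosen so that $B(m,n)/N$ contains a copy of every recursively presented group in $\BB$.
\end{theoremintro}

To our knowledge, no non-trivial finitely generated normal subgroup of infinite index was known in a free Burnside group. The closest earlier result is the version for $\BB$ of Rips' construction \cite{Rips}, due to Coulon and Gruber \cite{CG}. There the ambient group is built for the purpose, with defining relations that force the subgroup to be normal. In Theorem \ref{intro: free} the ambient group has no relations besides the law.

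Two other lines of work are related. Proper non-trivial normal subgroups of $B(m,n)$ are never free in $\BB$, by results of Olshanskii and Atabekyan (see \cite{Atabekyan}). And Theorem \ref{intro: free} requires the first $\ell^2$-Betti number of $B(m,n)$ to vanish \cite{Gaboriau}. This vanishing was proved by Feldkamp and Kionke for large prime exponents \cite{FK}, and recently Donoso-Echenique and Silva proved that $B(m,n)$ has cost $1$ for odd $n\geq665$ \cite{DS}.

\paragraph{Free products}
The phenomenon is not limited to free groups of the variety. Let $F_1\fp F_2$ denote the free product of $F_1$ and $F_2$ in $\BB$.

\begin{theoremintro}[Theorem \ref{thm: products}]\label{intro: products}
Let $F_1,F_2\in\BB$ be non-trivial and finitely generated. Then $F_1\fp F_2$ has a non-trivial finitely generated normal subgroup of infinite index which meets $F_1$ and $F_2$ trivially.
\end{theoremintro}

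\paragraph{Dynamics on the perfect kernel}
The dynamics in finite rank and in infinite rank turn out to be opposite.

\begin{theoremintro}[Theorems \ref{thm: Cantor} and \ref{thm: HTT}]\label{intro: dynamics}
\leavevmode
\begin{enumerate}[(i)]
\item For $2\leq m<\infty$, there is a continuous conjugation-invariant map from $\PK(B(m,n))$ onto a Cantor set. In particular, the action on the perfect kernel is not topologically transitive.
\item The action of $B(\N,n)$ on $\Sub(B(\N,n))=\PK(B(\N,n))$ is highly topologically transitive.
\end{enumerate}
\end{theoremintro}

For large odd exponents, this settles both of the transitivity questions in \cite[Question 3.9]{AG}. That question also asks for a description of $\PK(B(m,n))$, which we do not obtain; see Section \ref{sec: questions}. We do show that this set cannot be recognised algorithmically, in contrast with the case of free groups.

\begin{corollaryintro}[Corollary \ref{cor: undecidable}]
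Let $m\geq2$. No algorithm decides, given a finite subset $Y$ of $B(m,n)$, whether $Y$ generates $B(m,n)$. The same holds for deciding whether $\la Y\ra$ has finite index, and for deciding whether $\la Y\ra$ belongs to the perfect kernel.
\end{corollaryintro}

\paragraph{The method}
In a group of exponent $n$, the familiar identity
\begin{equation}\label{eq: identity}
y\cdot (tyt^{-1})\cdot(t^2yt^{-2})\cdots(t^{n-1}yt^{-(n-1)})=(yt)^nt^{-n}=1
\end{equation}
shows that a subgroup containing $n-1$ of these conjugates of $y$ contains the last one. This gives a rule by which a set of conjugators can grow. We call a finite set a \emph{seed} if, in one step of this rule, it captures its translates by the generators (Definition \ref{def: seed}). In Section \ref{sec: seeds} we show that if $G/N$ has a seed, then finite generation of $N$ follows from finite generation as a normal subgroup.

The remaining task is to find an infinite group in $\BB$ with a seed. We do so in Section \ref{sec: construction}, by arranging the required cosets along a finite graph of large girth. This graph depends on $n$, so we need a small cancellation theorem whose critical exponent does not depend on the presentation. Such a theorem was proved by Coulon and Gruber \cite{CG}, and it is the deep input of this paper.

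\section{Notation and preliminaries}\label{sec: prelim}

\paragraph{The Burnside variety.}
For a group $G$, let $G^n$ be the subgroup generated by all $n$-th powers. For $F_1,F_2\in\BB$ we set $F_1\fp F_2=(F_1*F_2)/(F_1*F_2)^n$. Both factors are retracts of this group, and $B(k+l,n)=B(k,n)\fp B(l,n)$.

A normal subgroup is \defin{finitely normally generated} if it is the normal closure of a finite set. A group is \defin{finitely presented in $\BB$} if it is the quotient of some $B(k,n)$ by a finitely normally generated subgroup.

\begin{lemma}\label{lem: Tietze}
Let $G\in\BB$, and let $Q$ be the quotient of $G\fp B(k,n)$ by the normal closure of a finite set $R$. If the natural map $G\to Q$ is onto, then its kernel is finitely normally generated.
\end{lemma}

\begin{proof}
Let $\rho\colon G\fp B(k,n)\to G$ be a retraction which sends each free generator of $B(k,n)$ to an element of $G$ with the same image in $Q$. The quotient map factors through $\rho$, so the kernel of $G\to Q$ is the normal closure of $\rho(R)$.
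\end{proof}

In particular, if $G\in\BB$ is finitely generated and $Q$ is finitely presented in $\BB$, then every epimorphism $G\to Q$ has a finitely normally generated kernel.

We use the following known facts, valid for $m\geq 2$ and $n\geq n_0$ odd.
\begin{enumerate}[(B1)]
\item The group $B(m,n)$ is infinite, and the centraliser of each non-trivial element is cyclic of order $n$ \cite{Adian,Olshanskii-book}.
\item The group $B(2,n)$ contains a copy of $B(\N,n)$ \cite{Sirvanjan}.
\item The group $B(2,n)$ has uncountably many normal subgroups (Atabekyan; see \cite{CG} for a short proof).
\item Some group which is finitely presented in $\BB$ contains every recursively presented group in $\BB$. Some group which is finitely presented in $\BB$ has unsolvable word problem. Both results are due to Olshanskii \cite{Olshanskii-Higman}.
\end{enumerate}

\paragraph{The space of subgroups.}
The topology of $\Sub(G)$ is induced by the product topology of $\{0,1\}^G$. A subgroup belongs to $\PK(G)$ exactly when all its neighbourhoods are uncountable. When $G$ is finitely generated, its finite index subgroups are isolated points.

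For $N\trianglelefteq G$, the subgroups containing $N$ form a closed invariant subset which is equivariantly homeomorphic to $\Sub(G/N)$. This subset is clopen if $N$ is finitely generated \cite[Proposition 3.5]{AG}. We also recall that $\PK(B(\N,n))=\Sub(B(\N,n))$ \cite[Proposition 3.8]{AG}.

An action is \defin{highly topologically transitive} if, for every $r$ and all non-empty open sets $V_1,\dots,V_{2r}$, a single group element $g$ satisfies $gV_i\cap V_{r+i}\neq\emptyset$ for all $i\leq r$. The case $r=1$ is topological transitivity.

\paragraph{Graphical small cancellation.}
Let $(F_i)_{i\in I}$ be a finite family of non-trivial finitely generated groups in $\BB$, which we call the \defin{factors}. A \defin{block} of type $F_i$ is a copy of the labelled Cayley graph of $F_i$ with respect to all its non-trivial elements. A \defin{block graph} is a labelled graph $\Gamma$ which is a union of finitely many blocks, such that every type occurs, two blocks share at most one vertex, and two blocks of the same type are disjoint. A path in $\Gamma$ is determined by its label and any one of its vertices, taken at a given time.

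A path is \defin{reduced} if consecutive edges lie in different blocks. Equivalently, its label is a reduced word of the free product $*_iF_i$. The \defin{incidence graph} of $\Gamma$ is the bipartite graph which joins each block to each of its vertices. A closed path whose label is non-trivial in $*_iF_i$ has length at least half the girth of the incidence graph of its component.

Let $G(\Gamma)$ be the quotient of $*_iF_i$ by the labels of all closed paths, and let $G_n(\Gamma)=G(\Gamma)/G(\Gamma)^n$.

\begin{theorem}[Coulon--Gruber {\cite[Theorem 6.3]{CG}}]\label{thm: CG}
Let $\Gamma$ be a block graph over factors of which at least two are infinite. Assume the following.
\begin{enumerate}[(a)]
\item For each component $C$ of $\Gamma$ there is an integer $L_C$ such that every reduced path of length $L_C$ in $C$ is the only path in $\Gamma$ with its label, and every closed path in $C$ whose label is non-trivial in $*_iF_i$ has length at least $8L_C$.
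\item If $w$ is a cyclically reduced word of length at least $2$ and $w^{20}$ labels a path in $\Gamma$, then $w$ labels a closed path.
\end{enumerate}
Then every factor embeds in $G_n(\Gamma)$.
\end{theorem}

\begin{remark}
This is a special case of the cited theorem, with $p=20$; its critical exponent depends only on $p$. Indeed, (a) gives the graphical condition $C'_*(1/8)$. The condition on powers follows from (b) and the fact that the factors lie in $\BB$.

The remaining hypothesis in \cite{CG} is that $G(\Gamma)$ acts non-elementarily on its cone-off space, the Cayley graph with respect to all labels of paths in $\Gamma$. Since $\Gamma$ has finitely many components, each of finite diameter, this space is equivariantly quasi-isometric to the Cayley graph with respect to the union of the factors. The group $G(\Gamma)$ is hyperbolic relative to the factors \cite{Steenbock,GS}. Two of these are infinite, so each is a proper subgroup. They are also periodic, so $G(\Gamma)$ is not virtually cyclic. The action is therefore non-elementary \cite{Osin06,Osin16}.
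\end{remark}

\section{Seeds and finite generation}\label{sec: seeds}

\begin{definition}\label{def: seed}
Let $Q\in\BB$ be generated by a finite set $\Sigma$. A \defin{seed} for $(Q,\Sigma)$ is a finite non-empty subset $S\subseteq Q$ with the following property: for all $s\in S$ and $\sigma\in\Sigma$ there is $t\in Q$ such that
\[s\sigma t^j\in S\quad\text{for } j=1,\dots,n-1.\]
We say that $Q$ \defin{has a seed} if this holds for some $\Sigma$ and $S$.
\end{definition}

The image of a seed in a quotient of $Q$ is again a seed.

Let $G\in\BB$, let $\pi\colon G\to Q$ be an epimorphism, and let $S$ be a seed for $(Q,\Sigma)$. Choose a lift $\tilde\sigma\in G$ of each $\sigma\in\Sigma$, and let $L$ be the subgroup generated by these lifts. Since $\pi(L)=Q$, each $s\in S$ has a lift $\tilde s\in L$. For each pair $(s,\sigma)$, fix an element $t$ as in Definition \ref{def: seed}, together with a lift $\tilde t\in L$. Put $s_j=s\sigma t^j\in S$. The elements
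\begin{equation}\label{eq: E}
\tilde s\,\tilde\sigma\,\tilde t^{\,j}\,\tilde s_j^{\,-1}\qquad (s\in S,\ \sigma\in\Sigma,\ 1\leq j\leq n-1)
\end{equation}
form a finite subset $E$ of $\ker\pi$.

\begin{lemma}[Propagation]\label{lem: propagation}
Let $x\in G$. If a subgroup $H\leq G$ contains $E$ and contains $\tilde sx\tilde s^{-1}$ for every $s\in S$, then it contains $gxg^{-1}$ for every $g\in L$.
\end{lemma}

\begin{proof}
Say that $y\in G$ is \emph{good} if $\tilde sy\tilde s^{-1}\in H$ for every $s\in S$. We claim that if $y$ is good and $\sigma\in\Sigma$, then $\tilde\sigma y\tilde\sigma^{-1}$ is good.

Fix $s\in S$ and put $g=\tilde s\tilde\sigma$. For $1\leq j\leq n-1$ we have $g\tilde t^{\,j}=e_j\tilde s_j$ with $e_j\in E$. Hence
\[g\,\tilde t^{\,j}y\tilde t^{-j}\,g^{-1}=e_j\,(\tilde s_jy\tilde s_j^{-1})\,e_j^{-1}\in H .\]
By \eqref{eq: identity}, conjugated by $g$, the element $gyg^{-1}$ is the inverse of the product of these $n-1$ elements. So $gyg^{-1}\in H$, which proves the claim.

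The lifts $\tilde\sigma$ have finite order, so they generate $L$ as a monoid. As $x$ is good, $hxh^{-1}$ is good for every $h\in L$. Fix any $s\in S$. Every element of $L$ has the form $\tilde sh$ with $h\in L$, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm: seed}
Let $G\in\BB$ be finitely generated and let $N\trianglelefteq G$ be finitely normally generated. If $G/N$ has a seed, then $N$ is finitely generated.
\end{theorem}

\begin{proof}
We use the notation above with $Q=G/N$. Since $G=LN$ is finitely generated, there is a finite set $X\subseteq N$ such that $G=\la L,X\ra$. Enlarging $X$, we may assume that its normal closure is $N$.

The subgroup generated by the $L$-conjugates of $X$ contains $X$ and is normalised by $L$. It is therefore normal in $G$, and equal to $N$. By Lemma \ref{lem: propagation}, it follows that $N$ is generated by the finite set
\begin{equation}\label{eq: generators}
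E\cup\{\tilde sx\tilde s^{-1}\colon s\in S,\ x\in X\}.\qedhere
\end{equation}
\end{proof}

A seed also constrains the space of subgroups. Write $\Core(H)=\bigcap_{g\in Q}g^{-1}Hg$ for the normal core of $H\leq Q$.

\begin{corollary}\label{cor: core}
If $S$ is a seed of $Q$, then $\Core(H)=\bigcap_{s\in S}s^{-1}Hs$ for every $H\leq Q$. In particular, the map $\Core\colon\Sub(Q)\to\Sub(Q)$ is continuous.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem: propagation} with $G=Q$, so that $L=Q$ and $E=\{1\}$. The resulting formula shows that whether a given element lies in $\Core(H)$ depends only on whether finitely many given elements lie in $H$.
\end{proof}

\section{Infinite groups with a seed}\label{sec: construction}

\begin{theorem}\label{thm: construction}
Let $F_1,F_2\in\BB$ be finitely generated, and let $a\in F_1$ and $b\in F_2$ be non-trivial. There is a quotient $Q$ of $F_1\fp F_2$ by a finitely normally generated subgroup such that:
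\begin{enumerate}[(i)]
\item $Q$ is generated by $a$ and $b$, and has a seed;
\item $F_1$ and $F_2$ embed in $Q$, and $Q$ contains a copy of $B(2,n)$;
\item $Q$ has uncountably many normal subgroups of infinite index which meet $F_1$ and $F_2$ trivially.
\end{enumerate}
\end{theorem}

We define $Q$ using two families of relators. The first creates the seed. The second makes $a$ and $b$ generate the group.

\subsection{The presentation}\label{sec: presentation}

Write $a_1=a$ and $a_2=b$. Consider the graph with three vertices $o,o_1,o_2$ which has, for $i=1,2$, an edge numbered $0$ from $o$ to $o_i$ and edges numbered $1,\dots,n-1$ from $o_i$ to $o$. Since free groups are residually finite, this graph has a finite connected cover $\Upsilon$ of girth at least $100$.

Let $S$ be the set of vertices of $\Upsilon$ above $o$, and let $\LL$ be the set of the other vertices. For $\ell\in\LL$, define $i(\ell)\in\{1,2\}$ by the condition that $\ell$ lies above $o_{i(\ell)}$. Let $s_j(\ell)\in S$ be the other endpoint of the edge at $\ell$ numbered $j$. Because $\Upsilon$ is a cover,
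\begin{equation}\label{eq: cover}
\text{for all $s\in S$ and $i\in\{1,2\}$, exactly one $\ell\in\LL$ has $s_0(\ell)=s$ and $i(\ell)=i$.}
\end{equation}

For each $\ell\in\LL$, introduce a new factor $F_\ell\cong B(2,n)$ with basis $t_\ell,u_\ell$. Label the edges of $\Upsilon$ as follows:
\[s_0(\ell)\xrightarrow{\ a_{i(\ell)}\ }\ell,\qquad\qquad \ell\xrightarrow{\ t_\ell^{\,j}\ }s_j(\ell)\quad(1\leq j\leq n-1).\]

For the second family we adapt the Thue--Morse relators used in \cite{CG}. Let $x_1,\dots,x_r$ be a list consisting of finitely many non-trivial generators of $F_1$ and of $F_2$, and of all the $t_\ell$ and $u_\ell$. Put $M=1000r$. Let $\tau_k$ be the prefix with $k$ letters of the Thue--Morse word in the two letters $ab$ and $ab^{-1}$. These letters are distinct because $n$ is odd, and the Thue--Morse word contains no cube. For $1\leq i\leq r$, set
\[W_i=\prod_{k=M+1000(i-1)+1}^{M+1000i}a^{-1}b\,\tau_k,\qquad R_i=y_iW_i,\qquad
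y_i=\begin{cases}x_ib&\text{if }x_i\in F_1,\\ ax_i&\text{if }x_i\in F_2,\\ x_i&\text{otherwise.}\end{cases}\]
Each $R_i$ is cyclically reduced, and its length in the free product is at least $2000M$. All the indices $k$ that occur are distinct and satisfy $M<k\leq2M$.

Let $Q$ be the quotient of the free product in $\BB$ of $F_1$, $F_2$ and the $F_\ell$, by the words $R_1,\dots,R_r$ and the labels of the closed paths of $\Upsilon$. Since $\Upsilon$ is finite, finitely many of these relators suffice.

\begin{lemma}\label{lem: has seed}
The group $Q$ is generated by $a$ and $b$, and $(Q,\{a,b\})$ has a seed.
\end{lemma}

\begin{proof}
The relation $R_i=1$ expresses $x_i$ as a word in $a$ and $b$.

Fix a base vertex of $\Upsilon$. For a vertex $v$, let $\bar v\in Q$ be the label of any path from the base vertex to $v$. Given $s\in S$ and $i\in\{1,2\}$, take $\ell$ as in \eqref{eq: cover}. Then $\bar s\,a_i\,t_\ell^{\,j}=\overline{s_j(\ell)}$ for $1\leq j\leq n-1$. So $\{\bar s\colon s\in S\}$ is a seed.
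\end{proof}

\subsection{The small cancellation conditions}

We now realise $Q$ as $G_n(\Gamma)$ for a block graph $\Gamma$. To obtain part (iii) of the theorem, we allow one factor to vary. Fix $\ell_0\in\LL$ and a normal subgroup $K$ of $B(2,n)$ contained in the derived subgroup, and replace $F_{\ell_0}$ by $B(2,n)/K$. The elements $t_{\ell_0}$ and $u_{\ell_0}$ still have order $n$. Let $Q_K$ be the group defined by the same relators as before. It is the quotient of $Q$ by the normal closure of $K\leq F_{\ell_0}$.

The main component $\Theta$ of $\Gamma$ is obtained from $\Upsilon$ by completing its edges to blocks. For each $\ell\in\LL$, it has:
\begin{itemize}
\item a block $D_\ell$ of type $F_\ell$, whose vertices $1,t_\ell,\dots,t_\ell^{n-1}$ are $\ell,s_1(\ell),\dots,s_{n-1}(\ell)$;
\item a block $E_\ell$ of type $F_{i(\ell)}$, whose vertices $1$ and $a_{i(\ell)}$ are $s_0(\ell)$ and $\ell$.
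\end{itemize}
There are no other identifications between the blocks. Blocks of the same type are disjoint by \eqref{eq: cover}. After deleting its leaves, the incidence graph of $\Theta$ is a subdivision of $\Upsilon$, in which $D_\ell$ plays the role of $\ell$. Its girth is therefore at least $100$.

The other components are $C_1,\dots,C_r$, where $C_i$ is a circle labelled by $R_i$, with each edge completed to a block. Then $\Gamma=\Theta\sqcup C_1\sqcup\dots\sqcup C_r$ is a block graph and $G_n(\Gamma)=Q_K$.

Call an edge \emph{ordinary} if its type is $F_1$ or $F_2$, and \emph{special} otherwise. We make two observations.
\begin{enumerate}[(O1)]
\item \emph{A reduced path in $\Theta$ never has three consecutive ordinary edges.} Indeed, a vertex lying in two of the blocks $E_\ell$ belongs to $S$, and each $E_\ell$ contains only one vertex of $S$.
\item \emph{A reduced path in $C_i$ runs along the circle without backtracking, except possibly for its first and last edges.} In particular, if its length is at most $200M$, then it has at most one special edge, and it passes through the segment $y_i$ at most once.
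\end{enumerate}

\begin{lemma}\label{lem: Theta}
Condition (a) of Theorem \ref{thm: CG} holds for $\Theta$, with $L_\Theta=6$.
\end{lemma}

\begin{proof}
Closed paths with non-trivial label have length at least $50$.

Let $\gamma$ be a reduced path of length $6$ in $\Theta$, and let $\gamma'$ be a path in $\Gamma$ with the same label. By (O1), $\gamma$ contains an edge of some $D_\ell$ and a later edge of some $D_{\ell'}$, with at most two edges between them. By (O2), $\gamma'$ lies in $\Theta$.

In $\Theta$, the blocks $D_\ell$ and $D_{\ell'}$ are the only ones of their types. So $\gamma$ and $\gamma'$ both determine non-backtracking paths of length at most $6$ from $D_\ell$ to $D_{\ell'}$ in the incidence graph. These coincide, because of the girth. Hence $\gamma$ and $\gamma'$ leave $D_\ell$ at the same vertex and at the same time, and $\gamma=\gamma'$.
\end{proof}

Call the occurrences of $a^{-1}$ in $W_i$ its \emph{markers}. All the other letters of $W_i$ from $F_1$ are equal to $a$, and $a\neq a^{-1}$. Two consecutive markers are separated by a word $b\tau_k$, of length $2k+1$. This length determines $i$ and the position of the two markers in $W_i$.

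\begin{lemma}\label{lem: circles}
Condition (a) of Theorem \ref{thm: CG} holds for each $C_i$, with $L_{C_i}=100M$.
\end{lemma}

\begin{proof}
Closed paths with non-trivial label have length at least $2000M$.

Let $\gamma$ be a reduced path of length $100M$ in $C_i$, and let $\gamma'$ have the same label. By (O1) and (O2), $\gamma'$ lies in some $C_{i'}$. Delete the first and last letters of the label, and the letters that $\gamma$ reads in $y_i$ or that $\gamma'$ reads in $y_{i'}$. At most six letters are deleted, and at most three intervals remain. One of them is a word $v$ of length at least $30M$, which $\gamma$ reads inside $W_i^{\pm1}$ and $\gamma'$ reads inside $W_{i'}^{\pm1}$.

Most letters of $v$ from $F_1$ equal $a$ if $v$ is read forwards, and equal $a^{-1}$ if it is read backwards. So the two signs agree. Consecutive markers are at distance at most $4M+2$, so $v$ contains two of them. Their distance determines the circle and the position of $v$ on it. Hence $\gamma=\gamma'$.
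\end{proof}

\begin{lemma}\label{lem: powers}
Condition (b) of Theorem \ref{thm: CG} holds.
\end{lemma}

\begin{proof}
Suppose that $w^{20}$ labels a path $\gamma$ in a component $C$. This path is reduced. If $19|w|\geq L_C$, then the subpaths of length $L_C$ starting at times $0$ and $|w|$ have the same label. They coincide by Lemmas \ref{lem: Theta} and \ref{lem: circles}, so $w$ labels a closed path. This covers the case $C=\Theta$.

It remains to exclude the case where $C=C_i$ and $19|w|<100M$. Here $\gamma$ has length less than $200M$, so (O2) applies. Discard the first and last copies of $w$, and the at most two consecutive copies which meet $y_i$. At least eight consecutive copies remain, and they are read inside $W_i^{\pm1}$. So $W_i$ has a subword $v^7$, where $v$ is a cyclic permutation of $w^{\pm1}$ that begins with a letter from $F_1$.

If $v$ contains a marker, then two different pairs of consecutive markers are at the same distance, which is impossible. Otherwise $v$ is a word in the letters $ab$ and $ab^{-1}$, and $v^7$ lies in some $\tau_k$. This contradicts the absence of cubes in the Thue--Morse word.
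\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: construction}]
Lemma \ref{lem: has seed} gives (i). It also shows that $F_1\fp F_2\to Q$ is onto, and the kernel is finitely normally generated by Lemma \ref{lem: Tietze}.

The set $\LL$ has at least three elements, so at least two factors are copies of $B(2,n)$ and are infinite. By Lemmas \ref{lem: Theta}--\ref{lem: powers} and Theorem \ref{thm: CG}, all the factors embed in $Q_K$, for every admissible $K$. Taking $K$ trivial gives (ii).

For general $K$, the kernel of $Q\to Q_K$ has infinite index, meets $F_1$ and $F_2$ trivially, and meets $F_{\ell_0}$ exactly in $K$. To prove (iii), it remains to see that there are uncountably many choices of $K$. The derived subgroup of $B(2,n)$ has finite index, and a subgroup of a countable group has finite index in only countably many subgroups. So intersecting the normal subgroups given by (B3) with the derived subgroup produces uncountably many groups $K$.
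\end{proof}

\section{Finitely generated normal subgroups}

\begin{theorem}\label{thm: free}
Let $m\geq2$ and let $P$ be finitely presented in $\BB$. Then $B(m,n)$ has a non-trivial finitely generated normal subgroup $N$ of infinite index such that $P$ embeds in $B(m,n)/N$.
\end{theorem}

Theorem \ref{intro: free} follows by taking for $P$ the first group in (B4).

\begin{proof}
Apply Theorem \ref{thm: construction} with $F_1=(\Z/n\Z)^2$ and $F_2=P\fp\Z/n\Z$. The resulting group $Q$ is infinite, contains $P$, is finitely presented in $\BB$, and has a seed. It is $2$-generated, so there is an epimorphism $B(m,n)\to Q$.

The kernel $N$ of this epimorphism is finitely normally generated by Lemma \ref{lem: Tietze}, and hence finitely generated by Theorem \ref{thm: seed}. It is non-trivial because $Q$ contains $(\Z/n\Z)^2$, whereas $B(m,n)$ does not, by (B1).
\end{proof}

\begin{theorem}\label{thm: products}
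Let $F_1,F_2\in\BB$ be non-trivial and finitely generated, and let $G=F_1\fp F_2$. Then $G$ has a non-trivial finitely generated normal subgroup $N$ of infinite index with $N\cap F_1=N\cap F_2=\{1\}$.
\end{theorem}

\begin{proof}
Let $Q$ be given by Theorem \ref{thm: construction}. Choose a non-trivial element $x$ of one of the normal subgroups in part (iii), and let $N$ be the preimage in $G$ of the normal closure of $x$. Then $N$ is non-trivial, has infinite index, and meets $F_1$ and $F_2$ trivially. It is finitely normally generated, and $G/N$ has a seed because it is a quotient of $Q$. We conclude by Theorem \ref{thm: seed}.
\end{proof}

The proofs are effective, which has the following consequence.

\begin{corollary}\label{cor: undecidable}
Let $m\geq2$. For a finite set $Y$ of words in the generators of $B(m,n)$, each of the following properties is algorithmically undecidable: $\la Y\ra=B(m,n)$; $\la Y\ra$ has finite index; $\la Y\ra\in\PK(B(m,n))$.
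\end{corollary}

\begin{proof}
By (B4), there is a group $P$ which is finitely presented in $\BB$ and has unsolvable word problem. Fix a finite presentation of $P$ in $\BB$ whose generators are non-trivial.

Given a word $w$ in these generators, write down the presentation of Section \ref{sec: presentation} with $F_1=\la a\ra\cong\Z/n\Z$, $F_2=P$ and $b=w$. It defines a group $Q_w$ whether or not $w$ is trivial in $P$, and the proof of Lemma \ref{lem: has seed} applies in both cases.

Let $N_w$ be the kernel of the epimorphism $B(m,n)\to Q_w$ which sends $z_1$ to $a$, $z_2$ to $w$, and the other generators to $1$. The relators $R_i$ express all the generators of $Q_w$ as explicit words in $a$ and $w$, and the seed is also given by explicit words. So the proof of Lemma \ref{lem: Tietze} and formulas \eqref{eq: E} and \eqref{eq: generators} compute from $w$ a finite generating set $Y_w$ of $N_w$.

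If $w=1$ in $P$, then $Q_w$ is generated by $a$. Hence $Y_w\cup\{z_1\}$ generates $B(m,n)$. Moreover $N_w$ has finite index, so it is not in the perfect kernel.

If $w\neq1$ in $P$, then $Q_w$ contains $B(2,n)$ by Theorem \ref{thm: construction}. Hence $N_w$ has infinite index and $Y_w\cup\{z_1\}$ generates a proper subgroup. By (B2), $Q_w$ contains $B(\N,n)$, so every neighbourhood of the trivial subgroup in $\Sub(Q_w)$ is uncountable. Therefore $N_w\in\PK(B(m,n))$.

An algorithm for any of the three properties would thus solve the word problem in $P$.
\end{proof}

\section{Dynamics on the perfect kernel}

\subsection{Finite rank}

The next theorem applies in particular to $B(m,n)=B(m-1,n)\fp\Z/n\Z$.

\begin{theorem}\label{thm: Cantor}
Let $G=F_1\fp F_2$, where $F_1,F_2\in\BB$ are non-trivial and finitely generated. There is a Cantor set $\mathcal C\subseteq\PK(G)$ consisting of normal subgroups, and a continuous conjugation-invariant retraction $\Sub(G)\to\mathcal C$.

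In particular, $\PK(G)$ contains infinitely many pairwise disjoint, non-empty, invariant clopen subsets, and has no dense orbit.
\end{theorem}

\begin{proof}
Let $Q=G/N$ be given by Theorem \ref{thm: construction}. By Theorem \ref{thm: seed}, $N$ is finitely generated. So the set $U$ of subgroups containing $N$ is clopen and invariant, and we may identify it with $\Sub(Q)$. By Corollary \ref{cor: core}, the conjugation-invariant map $\Core\colon U\to U$ is continuous.

The normal subgroups in $U$ form a closed set, which is uncountable by Theorem \ref{thm: construction}(iii). This set therefore contains a Cantor set $\mathcal C$, and $\mathcal C\subseteq\PK(G)$.

Every non-empty closed subset of a zero-dimensional compact metrisable space is a retract of it \cite{Kechris}. Choose a retraction $\rho\colon U\to\mathcal C$. The required map equals $\rho\circ\Core$ on $U$, and takes a constant value in $\mathcal C$ outside $U$. The last assertion follows by pulling back disjoint clopen subsets of $\mathcal C$.
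\end{proof}

\subsection{Infinite rank}

In infinite rank, an unused generator can serve as the conjugating element. We need the following special case of a theorem of Ivanov.

\begin{theorem}[Ivanov \cite{Ivanov}]\label{thm: Ivanov}
Let $A\in\BB$, and let $\mathcal G$ be an HNN-extension of $A$. If no non-trivial element of $\mathcal G$ fixes two distinct edges of the Bass--Serre tree, then $A$ embeds in $\mathcal G/\mathcal G^n$.
\end{theorem}

Indeed, if $g\in\mathcal G$ is not conjugate into $A$, then $A\cap gAg^{-1}\cap g^2Ag^{-2}$ is trivial. The hypotheses of \cite{Ivanov} follow from this.

Let $z_1,z_2,\dots$ be the basis of $B(\N,n)$, and let $B_k=\la z_1,\dots,z_k\ra$.

\begin{lemma}\label{lem: independent}
Let $k\geq2$ and $t=z_{k+1}$. Then $\la B_k,tB_kt^{-1}\ra=B_k\fp tB_kt^{-1}$.
\end{lemma}

\begin{proof}
Let $A=A_1\fp A_2$, where $A_1$ and $A_2$ are copies of $B(k,n)$. Let $\rho\colon A\to A_1$ be the retraction which kills $A_2$. It shows that $A_1$ meets every conjugate of $A_2$ trivially.

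Next, $A_1$ is malnormal in $A$. Suppose that $x\in A_1\smallsetminus\{1\}$ and $gxg^{-1}\in A_1$. Then $gxg^{-1}=\rho(g)x\rho(g)^{-1}$, so $\rho(g)^{-1}g$ centralises $x$. By (B1), the centralisers of $x$ in $A_1$ and in $A$ both have order $n$, so they are equal. Thus $g\in A_1$. By symmetry, $A_2$ is malnormal too.

Theorem \ref{thm: Ivanov} therefore applies to the HNN-extension $\mathcal G$ of $A$ whose stable letter conjugates the basis of $A_1$ to that of $A_2$. The quotient $\mathcal G/\mathcal G^n$ is free in $\BB$ on the basis of $A_1$ and the stable letter. It can thus be identified with $B_{k+1}$, in such a way that $A_1=B_k$ and $A_2=tB_kt^{-1}$.
\end{proof}

\begin{theorem}\label{thm: HTT}
The action of $B(\N,n)$ on $\Sub(B(\N,n))$ is highly topologically transitive.
\end{theorem}

\begin{proof}
Let $V_1,\dots,V_{2r}$ be non-empty open sets. For $k$ large enough, there are subgroups $H_i\leq B_k$ such that every subgroup $H$ with $H\cap B_k=H_i$ belongs to $V_i$. Put $t=z_{k+1}$ and
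\[\Lambda_i=\la H_i,\;tH_{r+i}t^{-1}\ra\qquad(1\leq i\leq r).\]
By Lemma \ref{lem: independent}, the group $\la B_k,tB_kt^{-1}\ra$ retracts onto each of its two factors, killing the other one. These retractions give
\[\Lambda_i\cap B_k=H_i\qquad\text{and}\qquad \Lambda_i\cap tB_kt^{-1}=tH_{r+i}t^{-1}.\]
Hence $\Lambda_i\in V_i$ and $t^{-1}\Lambda_it\in V_{r+i}$ for all $i\leq r$.
\end{proof}

\section{Remaining questions}\label{sec: questions}

The normal subgroups $N$ in Theorem \ref{thm: free} all lie in the perfect kernel, as in the proof of Corollary \ref{cor: undecidable}. Our construction therefore leaves the following part of \cite[Question 3.9]{AG} open.

\begin{question}
Does the perfect kernel of $B(m,n)$ contain every subgroup of infinite index? In particular, does $B(m,n)$ have a finitely generated maximal subgroup of infinite index?
\end{question}

Such a maximal subgroup would be an isolated point of $\Sub(B(m,n))$. By Theorem \ref{thm: seed}, one would exist if some infinite quotient of $B(m,n)$, finitely presented in $\BB$, had both a seed and a finitely generated maximal subgroup of infinite index.

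Section \ref{sec: seeds} is valid for every exponent. The assumption that $n$ is large and odd is needed only to produce an infinite group with a seed.

\begin{question}
Is there an infinite group in $\BB$ with a seed whenever $\BB$ contains an infinite finitely generated group? Is this at least true for large even exponents?
\end{question}

\end{document}
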